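\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}

\title{The nontriviality of the cokernel of $J$ in almost all stems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every odd prime $p$, the cokernel of $J$ has $p$-rank at least $c\log n$ in all but $O(X^{1-\delta})$ of the stems $n\leq X$. As a geometric corollary, the dimensions in which the sphere has a unique smooth structure have density zero.

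The main part of the proof is a construction, at every height, of Greek letter elements whose denominators are a fixed proportion of their periods. It uses a substitute for the Frobenius map, which exists after multiplication by a controlled power of $v_1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Milnor's discovery of an exotic $7$-sphere raised the following question.

\begin{question}\label{q}
In which dimensions $n\geq5$ is the standard smooth structure on $S^n$ the only one?
\end{question}

Let $\Theta_n$ be the group of homotopy $n$-spheres, and let $\Theta_n^{bp}$ be the subgroup of those that bound parallelizable manifolds. For $n\geq5$, the elements of $\Theta_n$ are the oriented diffeomorphism classes of smooth structures on $S^n$. Write $\pi_n$ for the $n$-th stable stem and $\pi_n/J$ for the cokernel of the $J$-homomorphism.

\begin{thm}[Kervaire--Milnor \cite{KM}]\label{km}
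For $n\geq5$, the group $\Theta_n/\Theta_n^{bp}$ is isomorphic to a subgroup of index at most $2$ in $\pi_n/J$.
\end{thm}

Wang and Xu \cite{WX} proved that the $2$-primary $\pi_{61}$ vanishes, and answered Question \ref{q} for odd $n$: the only such dimensions are $5$ and $61$. They made the following conjecture.

\begin{conj}[Wang--Xu]\label{conj}
If $n\geq5$ and $n\notin\{5,6,12,56,61\}$, then $S^n$ has an exotic smooth structure.
\end{conj}

Behrens, Hill, Hopkins and Mahowald \cite{BHHM} verified it for $n<140$. In large even dimensions, the known results come from periodic families in certain congruence classes. Behrens, Mahowald and Quigley \cite{BMQ} covered more than half of the even dimensions in this way. Further classes modulo $192$ are treated by Bhattacharya--Bobkova--Quigley \cite{BBQ}, Bobkova--Quigley \cite{BQ} and Carrick--Davies \cite{CD}. Hou, Kong and Xu \cite{HKX} recently showed that exotic complex projective spaces exist in a set of dimensions of density one. To our knowledge, the corresponding statement for spheres was open. It follows from our main theorem.

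\begin{thm}\label{main}
Let $p$ be an odd prime. There are constants $c,\delta>0$ such that
$$\operatorname{rank}_p(\pi_n/J)\geq c\log n$$
for all but $O(X^{1-\delta})$ of the positive integers $n\leq X$. Therefore, for some $\delta>0$, the number of $n\leq X$ for which $S^n$ has a unique smooth structure is $O(X^{1-\delta})$.
\end{thm}

The first claim is proved in Section \ref{s:stems}. Here is the deduction of the second.

\begin{proof}
Take $p=3$. By Theorem \ref{km}, the $3$-primary parts of $\Theta_n/\Theta_n^{bp}$ and $\pi_n/J$ agree for $n\geq5$. Hence $\Theta_n\neq0$ for all but $O(X^{1-\delta})$ of the $n\leq X$.
\end{proof}

The same argument gives $|\Theta_n/\Theta_n^{bp}|\geq3^{c\log n}$. Forgetting orientations at most halves the count, so we obtain the following corollary, which includes odd dimensions.

\begin{cor}
There are $c,\delta>0$ such that, for all but $O(X^{1-\delta})$ of the $n\leq X$, there are at least $n^c$ pairwise non-diffeomorphic exotic $n$-spheres that do not bound parallelizable manifolds.
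\end{cor}

\begin{rem}
Theorem \ref{main} also shows that the average $p$-rank of the first $X$ stems is at least a constant times $\log X$. Burklund \cite{Bur} asked for a proof that this average is unbounded. Unboundedness has been announced as a consequence of the disproof of the telescope conjecture \cite[Section 1.5]{BHLS}. Our proof does not use that disproof.
\end{rem}

\begin{rem}
We do not prove Conjecture \ref{conj}, nor that it has only finitely many exceptions. For each $k$, our elements occupy short intervals of stems below the multiples of a period proportional to $p^k$. We have no argument for the stems that avoid all of these intervals. We do not compute $c$ or $\delta$.
\end{rem}

Section \ref{s:stems} reviews earlier periodic families and reduces Theorem \ref{main} to an existence theorem and a nontriviality theorem. The existence theorem occupies Sections \ref{s:road} through \ref{s:lift}, and Section \ref{s:road} explains how its proof is divided. The nontriviality theorem is proved in Sections \ref{s:ext} and \ref{s:inj}, which can be read independently.

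\section{Greek letter elements in the stable stems}\label{s:stems}

\begin{notation}
We fix an odd prime $p$, put $q=2p-2$, and localize all spectra at $p$. Implied constants may depend on $p$ and on the heights and cohomological degrees under consideration. Write $\Ext^{s,n}(N)$ for $\Ext^{s,n}_{BP_*BP}(BP_*,N)$, and put
$$\cN^0=BP_*,\qquad \cN^i=BP_*/(p^\infty,v_1^\infty,\dots,v_{i-1}^\infty).$$
With $v_0=p$, the connecting maps of the sequences $0\to\cN^i\to v_i^{-1}\cN^i\to\cN^{i+1}\to0$ compose to the Greek letter map
$$\alpha^{(h)}:\Ext^{0,n}(\cN^h)\longrightarrow\Ext^{h,n}(BP_*).$$
Its target lies in the $E_2$-page of the Adams--Novikov spectral sequence.
\end{notation}

Miller, Ravenel and Wilson \cite{MRW} computed the $2$-line of this page. It contains the classes $\beta_{sp^n/j}$ for $j$ up to about $p^n$, and only some of these are known to survive. For $p\geq5$, Oka \cite{Oka} proved survival for $j$ up to a constant times $2^n$; see \cite{HW} for a summary and a later improvement at $n=2$. A wider range is asserted in \cite{Lin}, on the basis of the survival of the classes $h_0h_n$. The later paper \cite{HW} treats those questions as open, and we do not use \cite{Lin}.

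For a density theorem we need $j$ to be proportional to $p^n$. Moreover, the $\beta$-family lies in stems congruent to $-2$ modulo $q$, so we need other heights as well.

\begin{thm}\label{exist}
For each $h\geq2$ there are powers $E_2,\dots,E_h$ of $p$ with the following property. For all $k\geq0$, $t\geq1$ and $1\leq j\leq p^k$, the element
$$g(k,t,j)=\frac{v_h^{tE_hp^k}}{p\,v_1^j\,v_2^{E_2p^k}\cdots v_{h-1}^{E_{h-1}p^k}}\in\cN^h$$
is invariant, and $\alpha^{(h)}g(k,t,j)$ is a permanent cycle.
\end{thm}

The case $h=2$ says that, for some constant $\kappa$, the class $\beta_{sp^n/j}$ is a permanent cycle whenever $s\geq1$ and $j\leq p^{n-\kappa}$.

\begin{thm}\label{inj}
Let $h\geq2$ and $\epsilon=4^{-h}$. Let $X$ be large, and let $R$ be the largest power of $p$ with $R\leq X^\epsilon$. For all but $O(X^{1-\epsilon})$ of the degrees $0\leq n\leq X$, the map $\alpha^{(h)}$ is injective on the subgroup of $\Ext^{0,n}(\cN^h)$ annihilated by $(p,v_1^R,\dots,v_{h-1}^R)$.
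\end{thm}

We now reduce the first claim of Theorem \ref{main} to these two theorems.

\begin{proof}
The integers $2\leq h\leq2p-1$ represent all residues modulo $q$. So we may fix one such $h$ and consider the stems $n=qm-h$ with $0\leq qm\leq X$. Put
$$A=E_h|v_h|/q,\qquad B=\sum_{2\leq i<h}E_i|v_i|/q.$$
Then $g(k,t,j)$ has degree $q((tA-B)p^k-j)$. Call $k\geq1$ \emph{good} for $m$ if
$$\lfloor m/p^{k-1}\rfloor\equiv-p(B+1)\pmod{pA}.$$
In this case $m=(tA-B)p^k-j$ with $t\geq1$ and $p^{k-1}<j\leq p^k$. Distinct good $k$ give distinct $j$, and therefore linearly independent elements $g(k,t,j)$ of degree $qm$.

Choose $l$ with $p^l\geq pA$, and put $K=\lfloor\frac{\epsilon}{2l}\log_pX\rfloor$. Let $m$ be uniformly distributed below the least multiple of $p^{lK}$ that exceeds $X$. Divide its lowest $lK$ digits in base $p$ into $K$ blocks of length $l$, numbered from $0$. Whatever the higher digits are, at least one value of the $b$-th block makes $lb+1$ good. So the number of good $k\leq lK$ dominates a binomial variable with parameters $K$ and $p^{-l}$. By Chernoff's bound, it is at least $r=Kp^{-l}/2$ except with probability at most $\exp(-Kp^{-l}/8)$. This probability is $O(X^{-\delta})$ for some $\delta>0$.

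For $k\leq lK$ and $X$ large, we have $E_ip^k\leq R$ for all $i$. Apply Theorems \ref{exist} and \ref{inj}, decreasing $\delta$ if necessary. For all but $O(X^{1-\delta})$ values of $m$, the group $\Ext^{h,qm}(BP_*)$ contains at least $r$ independent permanent cycles of order $p$.

The first possible Adams--Novikov differential is $d_{2p-1}$, and the $0$-line vanishes in positive degrees. Since $h\leq2p-1$, no nonzero combination of these cycles is a boundary. The $e$-invariant is injective on the odd primary image of $J$ \cite{Ada}, so this image meets filtration $2$ trivially. Hence $\pi_n/J$ has $p$-rank at least $r$, and $r$ is at least a constant times $\log X$.
\end{proof}

\section{Intuition and the proof of the existence theorem}\label{s:road}

In a commutative ring of characteristic $p$, if $x$ is invariant modulo $y$, then $x^{p^k}$ is invariant modulo $y^{p^k}$. In homotopy theory the Leibniz rule only doubles the exponent of $y$ at each step, which explains the $2^n$ in Oka's range. We recover growth like $p^k$ at the price of multiplying by $v_1^{c_0p^k}$. The constant $c_0$ depends only on $p$. We can therefore pay this price by starting with a large power of $v_1$ in the denominator.

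\begin{notation}
Let $S$ be the sphere. Let $M=S/p$, with its unital multiplication and its Adams self-map $v_1$. We regard the $v_i$ as elements of $MU_*$ through the ring map $BP\to MU$.

Let $L_i$ be the finite localization of $S$ that kills the finite spectra of type greater than $i$, and put $\bar L_i=L_i/S$. On a finite spectrum of type $i$, smashing with $L_i$ inverts a $v_i$-self-map \cite{HS,Mil3}.

For $i\geq2$, let $W_i$ be the endomorphism ring of a finite spectrum of type $i$. For $i=2$ we use $M/v_1$. Let $\cJ_i$ be the fiber of the unit $S\to W_i$, and let $\cJ_i^a$ be its $a$-th smash power.
\end{notation}

\begin{defn}
A spectrum $Z$ has $\cJ_i$-exponent at most $a$ if $\cJ_i^a\wedge Z\to Z$ is null. A class $g:S^n\to Y$ has $\cJ_i$-exponent at most $a$ if it extends over $S^n\wedge S/\cJ_i^a$.
\end{defn}

A $W_i$-module has exponent at most $1$, and exponents are subadditive in cofiber sequences. A class that factors through a spectrum of exponent at most $a$ has exponent at most $a$.

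\begin{thm}\label{lift}
There is a positive integer $c_0$, depending only on $p$, with the following property. Given $i\geq2$ and $a\geq1$, there are a power $E$ of $p$ and an integer $b$ such that, for all $w=p^k$ and $t\geq1$, there are classes
$$u_t\in\pi_*(M\wedge S/\cJ_i^{aw}),\qquad u_{-1}\in\pi_*(M\wedge L_i\wedge S/\cJ_i^{aw})$$
with $MU$-Hurewicz images $v_1^{c_0w}v_i^{tEw}\cdot1$ and $v_1^{c_0w}v_i^{-Ew}\cdot1$. Moreover, the image of $u_{-1}$ in $M\wedge\bar L_i\wedge S/\cJ_i^{aw}$ has $\cJ_{i+1}$-exponent at most $bw$.
\end{thm}

The proof of Theorem \ref{exist} has six steps.

\begin{enumerate}
\item \textbf{Step 1}: We build a small universal example $T_N$ for the problem of lifting an $N$-th power through a filtration. This is Theorem \ref{univ}.
\item \textbf{Step 2}: We solve the universal problem $K(1)$-locally, modulo $p$, through filtration $w=N/p^4$. This is Theorem \ref{kone}.
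\item \textbf{Step 3}: The obstruction is then $v_1$-power torsion. We show that $v_1^{c_0w}$ kills it. This is Theorem \ref{tors}.
\item \textbf{Step 4}: We transport the solution to an extended power over a space of dimension $w$. This is Theorem \ref{frob}.
\item \textbf{Step 5}: We apply it to powers of a $v_i$-self-map, and prove Theorem \ref{lift} in Section \ref{s:lift}.
\item \textbf{Step 6}: We use Theorem \ref{lift} once at each height from $2$ to $h$.
\end{enumerate}

\begin{rem}
The universal example is built from the stable summands of $\Omega^2S^3$, which Mahowald \cite{Mah} used to construct the classes $\eta_j$. Step 2 uses Browder's biprimitive spectral sequence \cite{Bro}. Step 3 rests on Miller's theorem, used much as in the banded vanishing lines of \cite{BHS}. Step 5 adapts the obstruction theory of Burklund \cite{Bur2}.
\end{rem}

We carry out Step 6 here.

\begin{proof}[Proof of Theorem \ref{exist}]
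Put $Y_i=M\wedge\bar L_1\wedge\dots\wedge\bar L_{i-1}$. The cofiber sequences $Y_i\to L_i\wedge Y_i\to Y_{i+1}$ realize the chromatic short exact sequences modulo $p$, so
$$BP_*Y_i=BP_*/(p,v_1^\infty,\dots,v_{i-1}^\infty).$$
Let $w=p^k$ and $\lambda_i=1+(h-i+1)c_0$. For $2\leq i\leq h$ we construct a class $g_i\in\pi_*Y_i$ with $MU$-Hurewicz image
$$\frac1{v_1^{\lambda_iw}v_2^{E_2w}\cdots v_{i-1}^{E_{i-1}w}}$$
and with $\cJ_i$-exponent at most $a_iw$. The constants $a_i$ and $E_i$ will not depend on $k$.

Let $g_2$ be the image of $v_1^{-\lambda_2w}\in\pi_*(L_1\wedge M)$. It factors through a suspension of $M/v_1^{\lambda_2w}$, which is built from $\lambda_2w$ copies of $M/v_1$. So we may take $a_2=\lambda_2$.

Given $g_i$, extend it over $S/\cJ_i^{a_iw}$. Apply Theorem \ref{lift} with $a=a_i$, and call the resulting constants $E_i$ and $a_{i+1}$. Suppressing suspensions, the extension and the multiplication of $M$ give a map
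$$M\wedge S/\cJ_i^{a_iw}\longrightarrow M\wedge Y_i\longrightarrow Y_i.$$
If $i<h$, smash this map with $\bar L_i$ and let $g_{i+1}$ be the image of $u_{-1}$. Its Hurewicz image is that of $g_i$ multiplied by $v_1^{c_0w}v_i^{-E_iw}$, and its $\cJ_{i+1}$-exponent is at most $a_{i+1}w$.

If $i=h$, take the image of $u_t$ instead, and apply the self-map $v_1^{w-j}$ of $M$. We get a class in $\pi_*Y_h$ whose $BP$-Hurewicz image is $g(k,t,j)$ under the inclusion $BP_*Y_h\subset\cN^h$. In particular, $g(k,t,j)$ is invariant. Push this class forward along the connecting maps $Y_h\to\Sigma^{h-1}M\to S^h$. The geometric boundary theorem \cite[Theorem 2.3.4]{Rav} shows that $\alpha^{(h)}g(k,t,j)$ is a permanent cycle.
\end{proof}

\section{A universal example}\label{s:univ}

In this section we establish Step 1.

\begin{notation}
A filtered spectrum $Z$ is a tower $\dots\to F^{r+1}Z\to F^rZ\to\cdots$, and smash products are Day convolutions. We call $r$ the weight, and write
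$$Z[a,b)=F^aZ/F^bZ,\qquad Z/w=Z[0,w).$$
The notation $S^n(r)$ means a sphere placed in weight $r$. Let $C$ be the filtered spectrum with $F^1C=S^{-1}$ and all other terms zero. Then
$$\gr C=S^0(0)\vee S^{-1}(1),\qquad[\Sigma^dC,Z]=\pi_d\gr^0Z.$$
We write $D_N(Z)=(Z^{\wedge N})_{h\Sigma_N}$.
\end{notation}

\begin{thm}\label{univ}
There are filtered spectra $T_N$, for $N\geq0$, with the following properties.
\begin{enumerate}
\item There are homotopy associative and unital pairings $T_a\wedge T_b\to T_{a+b}$, for which $T_0$ is central.
\item The graded ring $\gr T_0$ is the free $\mathbb{E}_2$-algebra on $S^{-1}(1)$. There is $x\in\pi_0\gr^0T_1$ such that $\gr T_N$ is free over $\gr T_0$ on $x^N$.
\item There are filtered maps $T_N\to T_N'\leftarrow T_N\wedge T_N$, compatible with the pairings, of which the second is an equivalence on $\gr$. They define a coassociative and counital coproduct on each $\gr T_N$, with $\Delta x^N=x^N\wedge x^N$.
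\item If $d$ is even, $w\geq1$ and $N=p^4w$, there is a map
$$\Sigma^{Nd}T_N/w\longrightarrow D_N(\Sigma^dC)/w$$
whose projection to $\gr^0=D_N(S^d)$ is the projection to $\gr^0=S^{Nd}$ followed by the inclusion of the bottom cell.
\end{enumerate}
\end{thm}

The configuration space of $r\geq1$ unordered points in the plane is equivalent to a finite complex of dimension $r-1$. So (2) implies that $\gr^rT_N$ is finite, with cells in dimensions $-r$ through $-1$.

\begin{proof}
Let $\mathrm{Fil}$ and $\mathrm{Gr}$ be the $\infty$-categories of compact filtered and compact graded spectra. By a monoidal category we mean an algebra in $\mathrm{Fil}$-modules in small idempotent complete stable $\infty$-categories. These form a presentable $\infty$-category \cite{BGT,Lur}. A monoidal category $\cA$ has filtered mapping spectra $\Hom_\cA$. Its base change $\gr\cA=\cA\otimes_{\mathrm{Fil}}\mathrm{Gr}$ is generated by the objects of $\cA$, and the mapping spectra between them are $\gr\Hom_\cA$.

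Define a \emph{line} in $\cA$ to be an object $L$ with a map $x:C\to\Hom_\cA(\one,L)$ whose class in $\gr^0$ is an equivalence $\one\to L$ in $\gr\cA$. Both $\Hom_\cA$ and its associated graded commute with limits and filtered colimits in $\cA$. So does the space of lines. It is therefore corepresented by a monoidal category $\cU$ with a universal line $(L,x)$. Put
$$T_N=\Hom_\cU(\one,L^{\otimes N}).$$
The tensor product gives the pairings in (1). Centrality is the Eckmann--Hilton argument: tensoring a map out of $\one$ on either side with an endomorphism of $\one$ is composition with that endomorphism.

For (2), observe that $\gr\cU$ corepresents lines in $\mathrm{Gr}$-linear monoidal categories. In such a category $C$ acts as $S^0(0)\vee S^{-1}(1)$. So a line consists of an equivalence $\one\to L$ and an arbitrary map $S^{-1}(1)\to\Hom(\one,L)$. Equivalently, it is a map $S^{-1}(1)\to\Hom(\one,\one)$. The functor that sends an $\mathbb{E}_2$-algebra to its monoidal category of perfect modules is fully faithful and left adjoint to $\Hom(\one,\one)$ \cite[Section 4.8.5]{Lur}. Hence $\gr\cU$ is the category of perfect modules over the free $\mathbb{E}_2$-algebra on $S^{-1}(1)$, with $L$ identified with $\one$ by $x$. This proves (2).

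The line $(L\boxtimes L,x\boxtimes x)$ defines a monoidal functor $\cU\to\cU\otimes_{\mathrm{Fil}}\cU$, and the trivial line defines $\cU\to\mathrm{Fil}$. They are coassociative and counital by the universal property. Put $T_N'=\Hom(\one,L^{\otimes N}\boxtimes L^{\otimes N})$. By the description of $\gr\cU$, the map $T_N\wedge T_N\to T_N'$ is an equivalence on $\gr$. This proves (3).

For (4), let $A=\bigvee_ND_N(\Sigma^dC)$ be the free $\mathbb{E}_\infty$-algebra on $\Sigma^dC$, with the additional grading by $N$. Its category $\cA$ of perfect graded modules has an object $L$, a shift of the unit, with
$$\Hom_\cA(\one,L^{\otimes N})=A_N:=\Sigma^{-Nd}D_N(\Sigma^dC).$$
The generator gives $x:C\to A_1$. Let $\cA\to\cA'$ be the universal symmetric monoidal $\mathrm{Fil}$-linear functor that makes $(L,x)$ a line. It exists by the same corepresentability argument. Its base change $\gr\cA'$ is obtained from $\gr\cA$ by inverting $x$, so it consists of the perfect modules over $(\gr A)[x^{-1}]$. With $A_N'=\Hom_{\cA'}(\one,L^{\otimes N})$, we obtain filtered maps
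$$T_N\longrightarrow A_N'\longleftarrow A_N$$
that preserve $x^N$. Here
$$\gr^rA_N=\Sigma^{-(N-r)d}D_{N-r}(S^d)\wedge\Sigma^{-rd}D_r(S^{d-1}),$$
and $\gr^rA_N'$ is the colimit of these spectra under multiplication by $x$.

Since $d$ is even, the Thom isomorphism identifies the homology of $\Sigma^{-md}D_m(S^d)$ with that of $B\Sigma_m$. By Nakaoka's theorem \cite{Nak}, the map $H_j(B\Sigma_m)\to H_j(B\Sigma_\infty)$ is injective, and is an isomorphism for $j\leq m/2$. The second smash factor has no cells below dimension $-r$. So the cofiber of $\gr^rA_N\to\gr^rA_N'$ is $(\lfloor(N-r)/2\rfloor-r)$-connected. For $r<w$ and $N=p^4w$, it is in particular $2$-connected.

The spectrum $T_N/w$ has no cells above dimension $0$. Therefore its map to $A_N'/w$ lifts to $A_N/w$. The projection of this lift to $\gr^0A_N$ is the asserted map, because the two agree in $\gr^0A_N'$ and lifts are unique in this range.
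\end{proof}

\section{The $K$-theory of the universal example}\label{s:K}

We now establish Step 2.

\begin{thm}\label{kone}
Let $w$ be a power of $p$ and $N=p^4w$. The class $1\in\pi_0L_{K(1)}M$ lifts along the projection $T_N/w\to S^0$ to $\pi_0L_{K(1)}(M\wedge T_N/w)$.
\end{thm}

Let $K=KU\wedge M$. This is a homotopy commutative and associative ring spectrum with a K\"unneth isomorphism. We regard $K_*Z$ as an $\F_p$-vector space graded by parity. Let $E_j(T_N)$ be the spectral sequence of the filtration, with $E_1=K_*\gr T_N$ and with $d_j$ raising the weight by $j$. A class of weight $0$ survives to $E_j$ if and only if it lifts to $K_*(T_N/j)$.

By Theorem \ref{univ}, the pages $E_j(T_0)$ are connected commutative differential Hopf algebras. The pages $E_j(T_N)$ are modules over them, with compatible coproducts. We need three lemmas. The first is Yamaguchi's computation of $K(1)_*\Omega^2S^3$ \cite{Yam}, in our grading.

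\begin{lem}\label{yam}
As an algebra,
$$E_1(T_0)=\Lambda(h_0,h_1)\otimes\bigotimes_{i\geq0}\F_p[b_i]/(b_i^p),$$
where $h_i$ is odd of weight $p^i$ and $b_i$ is even of weight $p^{i+1}$.
\end{lem}

\begin{proof}
Up to an even shift in each weight, $\gr T_0$ is the stable splitting of $\Omega^2S^3_+$. By F.~Cohen's computation \cite{CLM}, its mod $p$ homology is $\Lambda(h_0,h_1,\dots)\otimes\F_p[b_0,b_1,\dots]$. Here $h_i$ has degree $-1$, $b_i$ has degree $-2$, and the Milnor operation acts by $Q_1h_{i+2}=\pm b_i^p$, vanishing on the other generators. The first Atiyah--Hirzebruch differential therefore leaves the stated algebra.

The classes $h_0$ and $h_1$ survive for degree reasons. The only odd class of the same weight as $b_i$ is $h_1(b_0\cdots b_{i-1})^{p-1}$, of degree $-1-qi$. It is not hit, since differentials have length congruent to $1$ modulo $q$. So the spectral sequence collapses. Finally, $b_i^p$ has filtration at most $-2p$, whereas the nonzero even classes of its weight have filtration $-2$. Hence $b_i^p=0$.
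\end{proof}

Call a connected commutative Hopf algebra $H$, graded by weight and parity, \emph{admissible} if it is finite dimensional in each weight and $p$-th powers vanish on its augmentation ideal. Filter $H$ by powers of this ideal. The associated graded is primitively generated, so it has the form
$$u(P)=\Lambda(P_{\mathrm{odd}})\otimes\operatorname{Sym}(P_{\mathrm{even}})/(p\text{-th powers}),$$
with space of primitives $P$. We call a homogeneous basis of $P$ the \emph{generators} of $H$. Their weights and parities are determined by the Poincar\'e series of $H$. A nonzero homogeneous primitive of $H$ has primitive leading term, so it has the weight and parity of some generator.

\begin{lem}\label{moves}
Let $H$ be an admissible differential Hopf algebra with at most two odd generators, whose differential is odd and raises the weight. Then its homology is admissible, and the generators of the homology arise from those of $H$ by a sequence of moves. Each move deletes an even generator, of some weight $b$, and increases the weight of an odd generator by $(p-1)b$. The sequence may be infinite, but it stabilizes in each weight.
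\end{lem}

\begin{proof}
Admissibility is inherited by homology. The filtration by powers of the augmentation ideal gives a spectral sequence of Hopf algebras that starts at $u(P)$ and stabilizes in each weight.

On a page of the form $u(P)$, the differential preserves $P$. Split the complex $P$ into its homology and at most two acyclic pairs. Each pair consists of an odd class $y$ and an even class $z$, with $dy=z$ or $dz=y$. In both cases the corresponding tensor factor has homology $\Lambda(yz^{p-1})$. This is a connected Hopf algebra of dimension two, so its generator is primitive. Thus the next page is again of the form $u(P')$, and $P'$ arises from $P$ by moves. The limit page has the same Poincar\'e series as the homology of $H$.
\end{proof}

\begin{lem}\label{double}
If $x^N$ lifts to $K_0(T_N/w)$, then $x^{pN}$ lifts to $K_0(T_{pN}/2w)$.
\end{lem}

\begin{proof}
Let $\tilde x$ be a lift. The boundary maps $\partial:K_*(T_N/w)\to K_{*-1}T_N[w,2w)$ form a derivation. Multiplication by $\tilde x$ is an isomorphism $K_*T_0[w,2w)\to K_*T_N[w,2w)$, as one sees by filtering by weight. So $\partial\tilde x=\xi\tilde x$ with $\xi$ central, and $\partial(\tilde x^p)=p\,\xi\tilde x^p=0$.
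\end{proof}

\begin{proof}[Proof of Theorem \ref{kone}]
Write $w=p^l$. The case $l=0$ is trivial, so assume $l\geq1$. Let $w_k\leq\infty$ be the supremum of the $j$ for which $x^{p^k}$ survives to $E_j$. By Lemma \ref{double}, $w_{k+1}\geq2w_k$.

If $w_k$ is finite, then
$$d_{w_k}(x^{p^k})=\eta_k\,x^{p^k}$$
for a nonzero odd class $\eta_k\in E_{w_k}(T_0)$ of weight $w_k$. Since $\Delta x^{p^k}=x^{p^k}\otimes x^{p^k}$, the class $\eta_k$ is primitive. So $w_k$ is the weight of an odd generator of that page.

The page $E_1(T_0)$ has two odd generators, and it has $l-1$ even generators of weight less than $w$. Suppose that $m$ of these even generators remain on $E_w(T_0)$. By Lemma \ref{moves}, each new odd generator of weight less than $w$ uses up one of the others. So at most $2+(l-1-m)$ weights less than $w$ occur as weights of odd generators on the pages up to $E_w$. The finite $w_k$ are distinct, and therefore
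$$w_{l+1-m}\geq w,\qquad w_{l+2-m}\geq2w.$$

Let $\tilde x\in K_0(T_{p^{l+2-m}}/2w)$ lift $x^{p^{l+2-m}}$. Let $\psi$ be the Adams operation for a generator of $(\mathbb{Z}/p^2)^\times$. It is multiplicative, and $\psi\tilde x=(1+y)\tilde x$ for some $y\in K_0(T_0/2w)$ that vanishes in weight $0$.

Let $H$ be the image of the ring map $K_*(T_0/2w)\to K_*(T_0/w)$. The leading term of a nonzero element of $H$ has weight $r<w$. It survives to $E_w$, because the element lifts to $T_0[r,2w)$. It is not a boundary, because every differential into weight $r$ already occurs in $T_0/w$. So $\dim H$ is at most the dimension of $E_w(T_0)$ in weights less than $w$, which is at most $4p^m$.

The image of $y$ in $H$ is nilpotent, so its $p^{m+2}$-th power is zero. By centrality, $\tilde x^{p^{m+2}}$ is fixed by $\psi$ in $K_0(T_N/w)$, where $N=p^{l+4}$.

For any $Z$, the spectrum $L_{K(1)}(M\wedge Z)$ is the fiber of $\psi-1$ on $K\wedge Z$ \cite{Bou}. Hence this class lifts to $\pi_0L_{K(1)}(M\wedge T_N/w)$. The lift projects to $1$, since $\pi_0L_{K(1)}M\to\pi_0K$ is injective.
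\end{proof}

\section{A linear bound on $v_1$-torsion}\label{s:tors}

In this section we establish Step 3.

\begin{thm}\label{tors}
There is a positive integer $c_0$, depending only on $p$, with the following property. Let $w\geq1$, and let $Y$ be a finite spectrum with cells in dimensions $-w$ through $0$. If $z\in\pi_{-1}(M\wedge Y)$ vanishes $K(1)$-locally, then $v_1^{c_0w}z=0$.
\end{thm}

Put $\sigma=p^2-p-1$, and note that $\sigma>q$. We use Miller's results \cite{Mil1,Mil2} on the mod $p$ Adams spectral sequence of $M$ in the following form.

The classes $v_1^i$ and $\alpha_1v_1^i$, for $i\geq0$, have filtrations $i$ and $i+1$. They form a basis of $\pi_*L_{K(1)}M$ in nonnegative degrees. There is a constant $c'$ such that, in stem $n$ and filtration $s\geq n/\sigma+c'$, the $E_3$-page is spanned by the classes that detect these elements.

Let $M=M_0\leftarrow M_1\leftarrow\cdots$ be the Adams tower, and let $\Phi_s$ be the fiber of $M_s\to L_{K(1)}M$.

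\begin{lem}\label{wedge}
If $n>0$ and $n/\sigma+c'\leq s\leq n/q$, then $\pi_n\Phi_{s+2}\to\pi_n\Phi_s$ is zero.
\end{lem}

\begin{proof}
Since $s\leq n/q$, the map $\pi_{n+1}M_s\to\pi_{n+1}L_{K(1)}M$ is onto. So $\pi_n\Phi_s$ injects into $\pi_nM_s$.

Let $\xi\in\pi_nM_{s+2}$ vanish $K(1)$-locally. Its image in $\pi_nM$ has filtration at least $s$, so this image is zero by Miller's theorem. Suppose that $\xi$ were nonzero in $\pi_nM_s$. Then there would be a nonzero differential from filtration less than $s$ to filtration at least $s+2$ in stem $n$. It would have length at least $3$, which is impossible because $E_3=E_\infty$ at its target.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tors}]
Put $a=c_0w$ and $s=\lceil(aq+w)/\sigma+c'\rceil$. Since $q/\sigma<1$, we can choose $c_0$ so that $s+2(w+1)\leq a-1$ for all $w\geq1$.

The map $v_1^a$ has Adams filtration at least $a$. Hence $v_1^az$ lifts to $M_{s+2(w+1)}\wedge Y$. It vanishes $K(1)$-locally, so it lifts further to $\pi_{aq-1}(\Phi_{s+2(w+1)}\wedge Y)$.

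The cells of $Y$ contribute the groups $\pi_n\Phi_{s'}$ with $aq-1\leq n\leq aq-1+w$. Lemma \ref{wedge} applies to all of them for $s\leq s'\leq s+2w$. So each map $\Phi_{s'+2}\to\Phi_{s'}$ moves our class to the next lower skeleton of $Y$. After $w+1$ such maps the class is zero.
\end{proof}

\section{A Frobenius class}\label{s:frob}

We combine the previous three sections to establish Step 4. Let $w=p^k$ and $N=p^4w$. Let $B$ be the $w$-skeleton of a CW model of $B\Sigma_N$ of finite type. For an object $Z$ with an action of $\Sigma_N$, write $Z_{hB}$ for the colimit over $B$ of the associated local system.

\begin{thm}\label{frob}
For every even $d$ there is a class
$$\varphi\in\pi_*\big(M\wedge((\Sigma^dC)^{\wedge N}/w)_{hB}\big)$$
whose projection to $M\wedge D_N(S^d)$ is $v_1^{c_0w}$ on the bottom cell.
\end{thm}

\begin{proof}
The obstruction to lifting $1\in\pi_0M$ to $M\wedge T_N/w$ lies in $\pi_{-1}(M\wedge T_N[1,w))$. It vanishes $K(1)$-locally by Theorem \ref{kone}, so $v_1^{c_0w}$ kills it by Theorem \ref{tors}. Thus $v_1^{c_0w}$ lifts to $M\wedge T_N/w$.

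The spectrum $Z=(\Sigma^dC)^{\wedge N}/w$ has no cells below dimension $Nd-w+1$. So the cofiber of $Z_{hB}\to Z_{h\Sigma_N}$ has no cells below dimension $Nd+2$. The source of the map in Theorem \ref{univ}(4) has dimension at most $Nd$, so this map factors through $Z_{hB}$. Let $\varphi$ be the image of the lift of $v_1^{c_0w}$.
\end{proof}

\section{Lifting powers of periodic classes}\label{s:lift}

In this section we prove Theorem \ref{lift}, which is Step 5. We keep the notation $w$, $N$, $B$ of Section \ref{s:frob}. Fix $i$ and $a$, and put $m=a+1$ and $Q=S/\cJ_i^m$.

Let $\cI$ be the filtered spectrum with $F^r\cI=S$ for $r\leq0$, with $F^1\cI=\cJ_i^m$, and with $F^r\cI=0$ for $r\geq2$. Thus $\gr^0\cI=Q$. The map $F^w(\cI^{\wedge N})\to S$ is equivariant for the trivial action on $S$. We state three lemmas and use them to prove the theorem. Their proofs follow.

\begin{lem}\label{self}
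There are a power $e$ of $p$ and a $v_i$-self-map $f$ of $Q$ that induces multiplication by $v_i^e$ on $MU_*Q$.
\end{lem}

\begin{lem}\label{deep}
The composite $F^w(\cI^{\wedge N})_{hB}\to S\to S/\cJ_i^{aw}$ is null.
\end{lem}

\begin{lem}\label{pole}
Let $P$ be the Spanier--Whitehead dual of $\cJ_{i+1}^{b_0}$, with its natural map $S\to P$. Then $(P^{\wedge N}/S)_{hB}$ has $\cJ_{i+1}$-exponent at most $b_0N+w$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{lift}]
By Lemma \ref{deep} there is a map $\cI^{\wedge N}/w\to S/\cJ_i^{aw}$ of local systems on $B$, with constant target, that is compatible with the maps from $S$. Put $E=p^4e$. We first construct $u_{-1}$.

The spectrum $L_i$ is the colimit of the duals $D\cJ_{i+1}^{b}$. Indeed, the transition maps have cofibers of type at least $i+1$, and they become null after smashing with $W_{i+1}$. So the class $f^{-1}\cdot1\in\pi_d(L_i\wedge Q)$, where $d=-e|v_i|$, comes from $P\wedge Q$ for some $P=D\cJ_{i+1}^{b_0}$. This choice does not depend on $w$. It defines a filtered map $\Sigma^dC\to P\wedge\cI$. Let $u_{-1}$ be the image of $\varphi$ under
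\begin{align*}
((\Sigma^dC)^{\wedge N}/w)_{hB}&\longrightarrow(P^{\wedge N}\wedge\cI^{\wedge N}/w)_{hB}\\
&\longrightarrow(P^{\wedge N})_{hB}\wedge S/\cJ_i^{aw}\longrightarrow L_i\wedge S/\cJ_i^{aw}.
\end{align*}
The last map uses the $\mathbb{E}_\infty$-multiplication of $L_i$. After projection to $\bar L_i$, the composite factors through $(P^{\wedge N}/S)_{hB}\wedge S/\cJ_i^{aw}$. By Lemma \ref{pole}, the bound on the exponent holds with $b=p^4b_0+1$.

To find the Hurewicz image, let $T=MU[v_i^{-1}]$. This is an $\mathbb{E}_\infty$-algebra over $L_i$. The element $v_i$ already acts invertibly on $MU_*(M\wedge L_i\wedge S/\cJ_i^{aw})$, so it suffices to compute in $T$-homology.

The composite $\Sigma^dC\to P\wedge\cI\to T\wedge\cI$ corresponds to $v_i^{-e}\cdot1\in\pi_d(T\wedge Q)$. It is therefore homotopic, as a filtered map, to
$$\Sigma^dC\longrightarrow S^d(0)\xrightarrow{\ v_i^{-e}\ }T(0)\longrightarrow T\wedge\cI.$$
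Take $N$-th smash powers and multiply in $T$. We find that the map defining $u_{-1}$, followed by $L_i\to T$, factors as
$$((\Sigma^dC)^{\wedge N}/w)_{hB}\longrightarrow D_N(S^d)\longrightarrow T\longrightarrow T\wedge S/\cJ_i^{aw}.$$
The middle map is $v_i^{-eN}$ on the bottom cell. By Theorem \ref{frob}, the Hurewicz image of $u_{-1}$ is $v_1^{c_0w}v_i^{-Ew}\cdot1$.

For $u_t$, use the class $f^t\cdot1\in\pi_*Q$ in the same construction, with $P$ and $L_i$ replaced by $S$ and with $T$ replaced by $MU$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{self}]
By the periodicity theorem \cite[Theorem 9]{HS}, there is a self-map $f$ that induces $v_i^e$ on $K(i)_*Q$ for some power $e$ of $p$, and induces zero on the other Morava $K$-theories. Consider $f-v_i^e$ in the ring $\pi_*(BP\wedge Q\wedge DQ)$. Its $K(j)$-Hurewicz image is nilpotent for all $0\leq j\leq\infty$, so it is nilpotent \cite[Theorem 3]{HS}. The element $v_i$ is central, and the ring is killed by a power of $p$. Hence $f^{p^s}=v_i^{ep^s}$ for large $s$. Replace $f$ by this power and map $BP$ to $MU$.
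\end{proof}

For the remaining two lemmas, let $\cP$ be the stable $\infty$-category of additive spectrum-valued presheaves on finite spectra, with the Day convolution; see \cite[Section 2]{Pst}. The Yoneda embedding $\nu$ is additive and symmetric monoidal. The mapping spectrum from $\nu Z$ to $\nu Z'$ is the connective cover of the one from $Z$ to $Z'$. There is a symmetric monoidal, colimit preserving realization functor from $\cP$ to spectra, which sends $\nu Z$ to $Z$.

Let $\cP_{\leq j}$ consist of the finite extensions of objects $\Sigma^l\nu Z$ with $l\leq j$, and define $\cP_{\geq j}$ in the same way. These bounds add under smash products. Moreover,
$$[\cP_{\leq j},\cP_{\geq j+1}]=0.$$

Let $W$ be $W_i$ or $W_{i+1}$, let $\cJ$ be the fiber of its unit, and note that $DW\simeq W$. Let $\tilde\cJ$ be the fiber of $\one\to\nu W$. It realizes to $\cJ$ and lies in $\cP_{\geq-1}$. The unit $W\to W\wedge W$ is split, so for every finite $Z$ we have
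\begin{equation}\tag{$*$}
\tilde\cJ^l\wedge\nu(W\wedge Z)\simeq\Sigma^{-l}\nu(W\wedge\Sigma^l\cJ^l\wedge Z).
\end{equation}
The object $\one/\tilde\cJ^n$ is an extension of the objects $\tilde\cJ^l\wedge\nu W$ with $0\leq l<n$. In particular, it lies in $\cP_{\leq0}$. Finally, $Z_{hB}$ is a finite extension of objects $\Sigma^jZ$ with $0\leq j\leq w$.

\begin{proof}[Proof of Lemma \ref{deep}]
Take $W=W_i$. Define $\tilde\cI$ like $\cI$, using $\tilde\cJ^m\to\one$, and put $G=F^w(\tilde\cI^{\wedge N})_{hB}$. The object $F^w(\tilde\cI^{\wedge N})$ is an extension of objects
$$\tilde\cJ^{mr}\wedge(\one/\tilde\cJ^m)^{\wedge(N-r)},\qquad w\leq r\leq N.$$
By $(*)$, it follows that $G\wedge\nu W$ lies in $\cP_{\leq w-mw}=\cP_{\leq-aw}$. For $l<aw$, duality gives
$$[G,\tilde\cJ^l\wedge\nu W]=[G\wedge\nu W,\tilde\cJ^l]=0.$$
So every map $G\to\one/\tilde\cJ^{aw}$ is null. Now apply realization.
\end{proof}

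\begin{proof}[Proof of Lemma \ref{pole}]
Take $W=W_{i+1}$, and put $\tilde P=D\tilde\cJ^{b_0}$ and $G=(\tilde P^{\wedge N}/\one)_{hB}$. Forgetting the action, $\tilde P^{\wedge N}/\one$ is $\Sigma D(\one/\tilde\cJ^{b_0N})$. By $(*)$, the object $G$ is an extension of objects $\Sigma^j\nu(W\wedge Z)$ with $1\leq j\leq b_0N+w$.

Hence $G$ lies in $\cP_{\geq1}$. Using $(*)$ again, $\tilde\cJ^{b_0N+w}\wedge G$ lies in $\cP_{\leq0}$. So the map $\tilde\cJ^{b_0N+w}\wedge G\to G$ is null. Now apply realization.
\end{proof}

This completes the proof of Theorem \ref{exist}.

\section{The size of a line of the Adams--Novikov $E_2$-page}\label{s:ext}

The proof of Theorem \ref{inj} is a counting argument. It needs the following upper bound, in which $I_i=(p,v_1,\dots,v_{i-1})$.

\begin{thm}\label{small}
For each $i\geq1$ and $s\geq0$, the dimension of $\Ext^{s,n}(BP_*/I_i)$ is bounded by a polynomial in $\log(n+2)$.
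\end{thm}

Call a nonnegatively graded vector space \emph{small} if its dimension in degree $n$ has such a bound. Call it \emph{thin} if its total dimension in degrees at most $n$ has such a bound. The tensor product of a small space and a thin space is small.

Let $G=\operatorname{Spec}\F_p[t_1,t_2,\dots]$, with $\Delta t_n=\sum t_j\otimes t_{n-j}^{p^j}$. Let $G^{(l)}$ be its quotient $\operatorname{Spec}\F_p[t_1^{p^l},t_2^{p^l},\dots]$. Filter the cobar complex of $BP_*/I_i$ by powers of $(p,v_1,v_2,\dots)$. This gives the algebraic Novikov spectral sequence \cite[Section 4.4]{Rav}, which starts from $H^*(G;Q_i)$. Here
$$Q_i=\F_p[v_i,v_{i+1},\dots],\qquad v_n\longmapsto\sum_{i\leq j\leq n}v_j\otimes t_{n-j}^{p^j}.$$
The action on $Q_i$ factors through $G^{(i)}$. So it suffices to prove that $H^s(G^{(l)};Q_i)$ is small for all $i\geq1$ and $0\leq l\leq i$. We use two lemmas.

\begin{lem}\label{hs}
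Let $Z$ be a $G^{(l+1)}$-module such that $H^j(G^{(l+1)};Z)$ is small for $j<s$. Then
$$\dim H^s(G^{(l)};Z)_n\leq\dim H^s(G^{(l+1)};Z)_n+(\text{a polynomial in }\log(n+2)).$$
\end{lem}

\begin{proof}
The kernel of $G^{(l)}\to G^{(l+1)}$ is a product of copies of $\alpha_p$, with coordinates $t_n^{p^l}$. Its cohomology $H^*$ is free graded commutative on classes in $H^1$ and $H^2$ whose internal degrees grow geometrically. So each $H^t$ is thin. Filtering by internal degree gives trivial quotients, and hence $H^j(G^{(l+1)};Z\otimes H^t)$ is small for $j<s$. Apply the Hochschild--Serre spectral sequence.
\end{proof}

\begin{lem}\label{derham}
Let $\Omega^*$ be the de Rham complex of $Q_i$ over $\F_p[v_i]$. The map $v_i\,d:Q_i\to\Omega^1$ induces zero on $H^*(G^{(i)};-)$.
\end{lem}

\begin{proof}
Let $\mathfrak m$ be the augmentation ideal of the coordinate ring of $G^{(i)}$, with the conjugation action. For every module $Z$, the reduced coaction gives a natural equivariant map $Z\to Z\otimes\mathfrak m/\mathfrak m^2$. It induces a map of $\delta$-functors on cohomology that vanishes on $H^0$. Since $H^*$ is a universal $\delta$-functor, it vanishes in all degrees.

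For $Z=Q_i$, this map is the derivation that kills $v_i$ and sends $v_n$ to $v_i\otimes t_{n-i}^{p^i}$ for $n>i$. So it equals $v_i\,d$ under the $Q_i$-linear isomorphism $\Omega^1\cong Q_i\otimes\mathfrak m/\mathfrak m^2$ given by $dv_n\mapsto t_{n-i}^{p^i}$. This isomorphism is equivariant, because its product with the invariant non-zero-divisor $v_i$ is.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
We induct on $s$, for all $i$ and $l$ at once. By Lemma \ref{hs} it suffices to treat $l=i$. Write $H^j(-)$ for $H^j(G^{(i)};-)$, and put $a_n=\dim H^s(Q_i)_n$, which is finite. Throughout, $\pi(n)$ denotes some polynomial in $\log(n+2)$.

The kernel of $d$ on $Q_i$ is
$$Z=\bigoplus_{0\leq e<p}v_i^e\,Q_i^{\,p},$$
where $Q_i^{\,p}$ is the subring of $p$-th powers. The pair $(G^{(i+1)},Q_i^{\,p})$ is isomorphic to $(G^{(i)},Q_i)$ with degrees multiplied by $p$. Since $|v_i|$ is prime to $p$, only one value of $e$ contributes in each degree. By Lemma \ref{hs} and induction, $H^j(Z)$ is small for $j<s$, and
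$$\dim H^s(Z)_n\leq\max_{n'\leq n/p}a_{n'}+\pi(n).$$

Let $\mathcal B^t\subset\Omega^t$ be the exact forms, and let $\mathcal H^t$ be the de Rham cohomology. The module $\Omega^t$ is free over $Q_i$ on a thin set. By the Cartier isomorphism, $\mathcal H^t$ is free over $Z$ on the $t$-fold products of the classes $v_n^{p-1}dv_n$, which again form a thin set. Filtering by the degrees of these bases shows that $H^j(\Omega^t)$ and $H^j(\mathcal H^t)$ are small for $j<s$. There are exact sequences
\begin{gather*}
0\to\mathcal H^t\to\Omega^t/\mathcal B^t\to\mathcal B^{t+1}\to0,\\
0\to\mathcal B^{t+1}\to\Omega^{t+1}\to\Omega^{t+1}/\mathcal B^{t+1}\to0.
\end{gather*}
By induction on $j$, they show that $H^j(\Omega^t/\mathcal B^t)$ is small for all $t$ and all $j<s$.

Factor $d$ as $Q_i\to\mathcal B^1\to\Omega^1$. In degree $n$, the kernel of $d$ on $H^s(Q_i)$ has dimension at most
$$\dim H^s(Z)_n+\dim H^{s-1}(\Omega^1/\mathcal B^1)_n.$$
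By Lemma \ref{derham}, this kernel contains the image of multiplication by $v_i$. The kernel of multiplication by $v_i$ is a quotient of a shift of $H^{s-1}(Q_{i+1})$, which is small by induction. Altogether,
$$a_n\leq\max_{n'\leq(n+|v_i|)/p}a_{n'}+\pi(n).$$
Iterating this $O(\log n)$ times brings us to a bounded range of degrees, and proves the theorem.
\end{proof}

\section{The nontriviality of the Greek letter elements}\label{s:inj}

In this section we prove Theorem \ref{inj}. The idea is that a class killed by a connecting map produces a long tower in some $\Ext$ group. By Theorem \ref{small}, there is room for only a few such towers.

\begin{proof}[Proof of Theorem \ref{inj}]
Write $R=p^e$. For $1\leq i<h$ put
$$a_i=R^{4^i},\qquad P_i=R^{4^{i-1}+1},\qquad\rho_i=a_i/P_i.$$
Then $a_i\leq X$ and $\rho_i\geq R^2a_1\cdots a_{i-1}$.

Let $\mathfrak a_i=(p^e,v_1^{a_1},\dots,v_{i-1}^{a_{i-1}})$. The element $V_i=v_i^{P_i}$ is invariant modulo $\mathfrak a_i$. Indeed, $v_i^{P_i/R}$ is invariant modulo $\mathfrak a_i+(p)$ by the Frobenius, and taking the $R$-th power improves a congruence modulo $p$ to one modulo $p^e$. So all the $\mathfrak a_i$ are invariant.

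Let $A_0=BP_*$. For $1\leq i\leq h$, let $A_i\subset\cN^i$ be the cyclic subcomodule generated by $1/(p^ev_1^{a_1}\cdots v_{i-1}^{a_{i-1}})$. With $a_0=e$, the chromatic sequences restrict to exact sequences
$$0\to A_i\to v_i^{-a_i}A_i\to A_{i+1}\to0.$$

Let $g\in\Ext^{0,n}(\cN^h)$ be annihilated by $(p,v_1^R,\dots,v_{h-1}^R)$. Put $\gamma_h=g\in\Ext^{0,n}(A_h)$, and define $\gamma_i\in\Ext^{h-i,n}(A_i)$ by the successive connecting maps. Thus $\gamma_0=\alpha^{(h)}g$. Call $n$ \emph{$i$-bad} if some such $g$ has $\gamma_{i+1}\neq0$ and $\gamma_i=0$. We must bound the number of $i$-bad $n\leq X$ for each $0\leq i<h$.

First let $i\geq1$. Put $V=V_i$, $\rho=\rho_i$ and $H=\Ext^{h-i-1,*}(A_i)$. Since $V$ kills $g$, we can also form the connecting maps with the exponent $a_i$ replaced by $P_i$. By naturality, $\gamma_{i+1}$ is the image of a class in $\Ext(V^{-1}A_i/A_i)$ whose boundary is $\gamma_i$. Here $V^{-1}A_i$ means the submodule of $v_i^{-a_i}A_i$ consisting of the elements $z/V$.

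If $\gamma_i=0$, it follows that $\gamma_{i+1}$ is the image of $y/V$ for some $y\in H$ of degree $n+|V|$. Suppose that $V^jy\in V^{j+1}H$ for some $j<\rho$. Then $V^{\rho-1}y=V^\rho y'$ for some $y'\in H$. So in $\Ext(V^{-\rho}A_i)$ the class $y/V$ comes from $\Ext(A_i)$, and $\gamma_{i+1}=0$. Therefore, if $n$ is $i$-bad, then
$$(V^jH/V^{j+1}H)_{n+(j+1)|V|}\neq0\qquad\text{for all }0\leq j<\rho.$$
Summing over $n$ and $j$, we obtain
$$\rho\cdot\#\{i\text{-bad }n\leq X\}\leq\sum_{0\leq m\leq X+a_i|v_i|}\operatorname{length}H_m.$$

The comodule $A_i$ has a filtration with $e\,a_1\cdots a_{i-1}$ quotients, each a shift of $BP_*/I_i$ by $O(X)$. By Theorem \ref{small}, the right side is at most $Xa_1\cdots a_{i-1}$ times a polynomial in $\log X$. So the number of $i$-bad $n\leq X$ is at most $X/R^2$ times a polynomial in $\log X$. This is $O(X^{1-\epsilon})$.

Now let $i=0$. Since $pg=0$, the same argument shows that a $0$-bad $n$ gives a class $y\in\Ext^{h-1,n}(BP_*)$ with $p^{e-1}y\neq0$. The group $\Ext^{s,2u}(BP_*)$ is annihilated by $\ell^u-1$ for every $\ell\in\mathbb{Z}_{(p)}^\times$ \cite[Section 2]{Bur}. Taking $\ell=1+p$ shows that $p^{e-1}$ divides $n$. There are $O(X/R)=O(X^{1-\epsilon})$ such $n\leq X$.
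\end{proof}

This completes the proof of Theorem \ref{main}.

\end{document}
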